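\documentclass[reqno,a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[margin=2.7cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\M}{\mathcal M}
\newcommand{\X}{\mathcal X}
\newcommand{\V}{\mathcal V}
\newcommand{\A}{\mathcal A}
\newcommand{\He}{\mathfrak H}
\newcommand{\De}{\mathfrak D}
\newcommand{\one}{\mathbf 1}
\newcommand{\ion}{\Sigma_{\rm ion}}
\newcommand{\dis}{\Sigma_{\rm dis}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\tp}[2]{\langle\!\langle#1,#2\rangle\!\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
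\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\supp}{supp}

\title{The Born--Oppenheimer approximation and the semiclassical limit\\ for Coulomb molecules without a spectral gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Heisenberg--von Neumann equation of an arbitrary molecule, made of quantum electrons and nuclei with Coulomb interactions, as the mass ratio $\e^2$ tends to zero. The energy is below the ionization threshold. No gap in the electronic spectrum is assumed, and the eigenvalue crossings are arbitrary. For mixed states bounded by $C\e^n$ we prove that the Born--Oppenheimer approximation holds in trace norm with an error $O(\e^\gamma)$, $\gamma>0$. Below the dissociation threshold it remains valid up to times that are a negative power of $\e$. For all pure or mixed states whose Wigner measure does not charge a fixed null set, we prove that the nuclei follow classical molecular dynamics on every bounded time interval. The motion takes place on the analytic continuations of the electronic eigenvalues. We characterize the molecules for which this reduces to the usual ground state dynamics, and we show that the classical limit can fail to exist for $C^\infty$ matrix potentials.
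\end{abstract}

\section{Introduction}

This paper is about the limit $\e\to0$ in the Heisenberg--von Neumann equation of a molecule,
\begin{equation}\label{eq:vN}
i\e\p_t\rho^\e_t=[H_\e,\rho^\e_t],\qquad H_\e=-\frac{\e^2}2\Delta_x+h(x).
\end{equation}
Here $x\in\R^n$ collects the positions of the nuclei, $\e^2$ is the ratio of electronic to nuclear mass, and $h(x)$ is the Coulomb Hamiltonian of the electrons with clamped nuclei. Molecular dynamics replaces \eqref{eq:vN} by
\begin{equation}\label{eq:ODE}
\dot x=p,\qquad \dot p=-\nabla E(x),
\end{equation}
where $E(x)$ is an eigenvalue of $h(x)$. This involves two steps. The Born--Oppenheimer approximation replaces $H_\e$ by a Schr\"odinger operator with potential $E$, and the semiclassical limit leads from there to \eqref{eq:ODE}. Eigenvalue crossings obstruct both steps. The known results are of three kinds.

\smallskip\noindent
(A) If $E$ is separated by a gap from the rest of the spectrum, both steps are justified \cite{LP,GMMP,ST,Te}. Coulomb singularities are treated by Hagedorn \cite{Ha88} and by Martinez and Sordoni \cite{MS}. An isolated group of eigenvalues can be reduced to a matrix system, but this does not separate the eigenvalues within the group.

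\smallskip\noindent
(B) For smooth Hamiltonians whose crossings have a prescribed local form, the passage through a crossing is understood in detail. See \cite{Ha94,FG,CdV,LT,FL} for generic crossings and \cite{DFJ,FLR} for crossings of codimension one.

\smallskip\noindent
(C) One can take the first step for granted and study the scalar equation whose potential is the ground state energy $U=\inf\sigma(h)$, which is only Lipschitz at crossings. This program was started by Ambrosio, Friesecke and Giannoulis \cite{AFG} and continued in \cite{AFFGP}. Figalli, Ligab\`o and Paul \cite{FLP} proved convergence to the DiPerna--Lions--Ambrosio flow for mixed states with $\rho\le C\e^n$, when $U$ is the nuclear repulsion plus a bounded Lipschitz function with gradient in $BV_{\rm loc}$.

\smallskip
For a general molecule the hypothesis of (A) cannot be expected to hold globally, and no way of verifying those of (B) is known. As for (C), it is pointed out in \cite{AFG} that crossings put the scalar equation itself in doubt. We start from \eqref{eq:vN} and justify both steps for every molecule.
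\begin{enumerate}
\item For mixed states with $\rho\le C\e^n$, the Born--Oppenheimer approximation holds in norm with error $O(\e^\gamma)$. If the energy is too small to dissociate the molecule, the error is $O((1+|t|)\e^\gamma)$ for all $t$ (Theorem \ref{thm:BO}). This goes far beyond the Ehrenfest time $|\log\e|$, and the nuclei may return to the crossings any number of times.
\item There is a null set $\mathcal N\subset\R^{2n}$ such that both the Born--Oppenheimer approximation and the classical limit hold, on all bounded time intervals, for every family of states whose initial Wigner measure does not charge $\mathcal N$ (Theorem \ref{thm:classical}). Pure states concentrating at a point are allowed.
\item For ground state data of a neutral or positive molecule, the flow of (C) is the true limit if $U$ is analytic outside a closed set of zero $(n-1)$-dimensional measure. Otherwise an open set of such data ends in an excited state (Proposition \ref{prop:ground}).
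\end{enumerate}
As far as we know, these are the first such results for the Coulomb Hamiltonian that need no assumption on the crossings.

Some restrictions remain. We do not describe ionization. The exponent $\gamma$ depends on the molecule and is not explicit, and we give no rate for the second step. One also has to expect exceptional data, since a wave packet aimed at a conical crossing splits between two levels \cite{Ha94}.

The proofs rest on the analyticity of the Coulomb interaction. Smoothness is not enough, in contrast with (C): we construct a $C^\infty$ matrix potential for which the classical limit does not exist (Proposition \ref{prop:counter}). Hunziker's distortion \cite{Hu}, used in this context in \cite{KMSW,MS}, turns $h(x)$ locally into an analytic family. Rellich's theorem then shows that the eigenprojections continue analytically through all crossings, except on a set $S$ of codimension two. Related qualitative results are in \cite{KP,Ra}; we need, and prove, bounds that are polynomial in the distance to $S$. Outside $S$ we regularize the reduced resolvent, as in the adiabatic theorems without a gap for time dependent Hamiltonians \cite{AE,Bo,Te}. Near $S$ we use the bound $\rho\le C\e^n$ of \cite{AFFGP,FLP}. It is conserved by both the exact and the approximate evolution, so that removing an $r$-neighbourhood of $S$ costs only the area $O(r)$ of its boundary per unit time. This argument involves neither classical trajectories nor Gronwall's lemma, which is why it gives a power of $\e$ on long time intervals. For general states we use instead Egorov's theorem on the open set where the flow is defined, as is done for billiards in \cite{ZZ}.

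\section{The main results}

\subsection{Setting}

There are $M\ge2$ nuclei, with charges $Z_a>0$, masses $\mathsf m_a/\e^2$ and positions $X_a\in\R^3$, and $N\ge1$ electrons. We set $n=3M$ and $x=(\sqrt{\mathsf m_a}\,X_a)_{a\le M}\in\R^n$, and we take $\e\in(0,1)$. On $\He=\bigwedge^NL^2(\R^3;\C^2)$, with domain $\De=\He\cap H^2$, let
\[
h_{\rm el}(x)=-\frac12\Delta_y-\sum_{j,a}\frac{Z_a}{|y_j-X_a|}+\sum_{j<k}\frac1{|y_j-y_k|}.
\]
On $\Omega=\{x: X_a\ne X_b\text{ for }a\ne b\}$ we define
\[
h(x)=h_{\rm el}(x)+U_s(x),\qquad U_s(x)=\sum_{a<b}\frac{Z_aZ_b}{|X_a-X_b|}.
\]
By Kato's theorem, $H_\e$ is self-adjoint on the functions of $L^2(\R^n;\He)$ that are $H^2$ in all variables. Hardy's inequality gives, uniformly in $x,x'\in\R^n$,
\begin{equation}\label{eq:Hardy}
\begin{gathered}
h_{\rm el}(x)\ge-C,\qquad \|\phi\|_{\De}\le C\bigl(\|h_{\rm el}(x)\phi\|+\|\phi\|\bigr),\\
|\langle\phi,(h_{\rm el}(x)-h_{\rm el}(x'))\phi'\rangle|\le C|x-x'|\,\|\phi\|_{H^1}\|\phi'\|_{H^1}.
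\end{gathered}
\end{equation}
Hence $U(x)=\inf\sigma(h(x))$ and $\Sigma(x)=\inf\sigma_{\rm ess}(h(x))$ are continuous on $\Omega$, and $U\ge U_s-C$. The \emph{ionization} and \emph{dissociation} thresholds are
\[
\ion=\inf_\Omega\Sigma,\qquad \dis=\liminf_{\max|X_a-X_b|\to\infty}U(x).
\]
For neutral molecules both are larger than $\inf U$ (see \cite{Le} and the references there); the proofs do not use this. Spectral projections are written $\one_{H_\e>\Lambda}$, $\one_{h<\lambda}$, and so on.

\subsection{The Born--Oppenheimer manifold and its flow}\label{sec:M}

Fix $x^0\in\Omega$ and real functions $\theta_a\in C_c^\infty(\R^3)$ with $\theta_a=\delta_{ab}$ near $X^0_b$. For $x$ in a small ball around $x^0$, the map
\[
F_x(y)=y+\sum_a\theta_a(y)(X_a-X_a^0)
\]
is a diffeomorphism of $\R^3$ that sends $X^0_a$ to $X_a$. The associated \emph{distortion} is the family of unitary operators $\V(x)$ on $\He$ given by
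\[
(\V(x)^{-1}\phi)(y_1,\dots,y_N)=\phi(F_x(y_1),\dots,F_x(y_N))\prod_j\det\nabla F_x(y_j)^{1/2}.
\]
Its properties are recalled in the Appendix.

A \emph{chart} over a ball $B\subset\Omega$ consists of a real analytic function $E<\Sigma$ on $B$ and of isometries $u(x):\C^k\to\He$, $k\ge1$, such that:
\begin{itemize}
\item[-] $\V^{-1}u$ is real analytic with values in $\De^k$, for some distortion $\V$;
\item[-] $hu=Eu$ on $B$, and $\Ran u=\ker(h-E)$ on a dense subset of $B$.
\end{itemize}
The set where the last equality holds is open, because $\dim\ker(h-E)$ is upper semicontinuous. Therefore the germ of $E$ at a point determines the germ of $P=uu^*$.

Let $\M$ be the set of all germs of such functions $E$, with the usual sheaf topology. It is a Hausdorff real analytic manifold, and the base point map $\pi:\M\to\Omega$ is a local diffeomorphism. We regard charts as open subsets of $\M$ and $E,P$ as functions on $\M$, and we pull back the Euclidean coordinates and the Lebesgue measure. Thus $T^*\M=\M\times\R^n$, and we write $\pi(m,p)=(\pi m,p)$. Two different germs differ on a dense set, so that
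\begin{equation}\label{eq:orth}
P(m)P(m')=0\qquad\text{if }\pi m=\pi m',\ m\ne m'.
\end{equation}
In particular the fibres of $\pi$ are countable, and $\M$ is second countable by the Poincar\'e--Volterra theorem. The \emph{crossing set} is
\[
\X=\{m\in\M:\ \Ran P(m)\ne\ker(h(\pi m)-E(m))\}.
\]
For instance, the matrix ${\rm diag}(s,-s)$ would give two sheets $E=\pm s$, which pass through each other at $s=0$. A conical crossing would give two sheets from which the vertex is removed.

The spaces $\Ran P(m)$ form a smooth Hermitian bundle $\mathcal E$ over $\M$. It carries the Berry connection $\nabla^B=P\nabla$, which reads $\p_l+\A_l$ in a chart, with $\A_l=u^*\p_lu$. The \emph{Born--Oppenheimer Hamiltonian} $K_\e$ is the Friedrichs extension of
\[
\frac{\e^2}2(\nabla^B)^*\nabla^B+E\qquad\text{on }C_c^\infty(\M;\mathcal E).
\]
It is a differential operator on $\M$, and contains no coupling between different points of a fibre of $\pi$. By \eqref{eq:orth},
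\[
J:L^2(\M;\mathcal E)\to L^2(\R^n;\He),\qquad Jf(x)=\sum_{\pi m=x}f(m),
\]
is an isometry, and $J^*\psi(m)=P(m)\psi(\pi m)$.

Let $\Phi_t$ be the local flow of \eqref{eq:ODE} on $T^*\M$. Its Hamiltonian is $\mathcal H(m,p)=\frac12|p|^2+E(m)$. We denote by $G_T$ the open set of points $(m,p)$ with $m\notin\X$ whose trajectory is defined on $[0,T]$, and we set $G_\infty=\bigcap_TG_T$.

\begin{theorem}\label{thm:flow}
\begin{enumerate}[(i)]
\item There is a $\sigma$-compact set $\mathcal Z\supset\R^n\setminus\Omega$ with $\mathscr H^{n-1}(\mathcal Z)=0$ and the following property. If $x\notin\mathcal Z$ and $\Lambda<\Sigma(x)$, there are $\lambda\in(\Lambda,\Sigma(x))$ and a ball $B$ centred at $x$ such that $\pi^{-1}(B)\cap\{E<\lambda\}$ is a finite disjoint union of charts over $B$, whose projections add up to $\one_{h<\lambda}$. In particular $JJ^*=\one_{h<\Sigma}$.
\item The set $\X$ is closed and negligible. A trajectory starting in $G_T$ meets it only finitely many times during $[0,T]$.
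\item Almost every forward trajectory $(m(t),p(t))$ is either global, or has a finite lifespan at which $\pi m(t)\to x_*\in\Omega$ and $E(m(t))\to\Sigma(x_*)$. In particular $\{\mathcal H<\ion\}\setminus G_\infty$ is negligible.
\end{enumerate}
\end{theorem}

Consequently the set
\begin{equation}\label{eq:N}
\mathcal N=(\mathcal Z\times\R^n)\cup\pi\bigl(\{\mathcal H<\ion\}\setminus G_\infty\bigr)\subset\R^{2n}
\end{equation}
is $\sigma$-compact and Lebesgue negligible. It does not depend on the initial data.

\subsection{Assumptions on the initial data and main theorems}

Let $\rho^\e_0$ be nonnegative operators of trace one on $L^2(\R^n;\He)$, and let $\rho^\e_t$ solve \eqref{eq:vN}. We measure the error of the Born--Oppenheimer approximation by the Hilbert--Schmidt norm
\[
\mathscr D_\e(t)=\bigl\|\mathcal R_t\,(\rho^\e_0)^{1/2}\bigr\|_{\rm HS},\qquad
\mathcal R_t=e^{-itH_\e/\e}-Je^{-itK_\e/\e}J^*.
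\]
For a pure state this is the $L^2$ distance between the exact and the approximate wave function, phase included. In general
\[
\tr\bigl|\rho^\e_t-Je^{-itK_\e/\e}J^*\rho^\e_0Je^{itK_\e/\e}J^*\bigr|\le2\mathscr D_\e(t).
\]

In the first theorem we assume that, for some positive constants $C_0,R_0,\gamma_0$,
\begin{equation}\label{hyp:op}
\rho^\e_0\le C_0\,\e^n\,{\rm Id},
\end{equation}
\begin{equation}\label{hyp:tails}
\tr(\one_{H_\e>\Lambda}\,\rho^\e_0)+\tr(\one_{|x|>R_0}\,\rho^\e_0)\le C_0\,\e^{\gamma_0}.
\end{equation}
No regularity of the data is required, and they may sit on the crossings.

\begin{theorem}\label{thm:BO}
Assume \eqref{hyp:op} and \eqref{hyp:tails} with $\Lambda<\ion$.
\begin{enumerate}[(i)]
\item For every $T$ there are $C,\gamma>0$ such that $\mathscr D_\e(t)\le C\e^\gamma$ for $|t|\le T$.
\item If also $\Lambda<\dis$, there are $C,\gamma>0$ such that
\[
\mathscr D_\e(t)\le C(1+|t|)\,\e^\gamma\qquad\text{for all }t\in\R.
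\]
\end{enumerate}
The constants depend only on the molecule, on $\Lambda,C_0,R_0,\gamma_0$, and in (i) on $T$.
\end{theorem}

To state the classical limit, let $\tilde W_\e\rho(x,p)$ be the Husimi transform of $\rho$ in the nuclear variables. It is a nonnegative trace class operator on $\He$ (see the Appendix). We define a probability measure on $\R^{2n}$ and a measure on $T^*\M$ by
\[
\omega^\e_t=\tr\bigl(\tilde W_\e\rho^\e_t(x,p)\bigr)\,dx\,dp,\qquad
\nu^\e_t=\tr\bigl(P(m)\,\tilde W_\e\rho^\e_t(\pi m,p)\bigr)\,dm\,dp.
\]
The first is the phase space distribution of the nuclei. The second also records the electronic level, and $\pi_\#\nu^\e_t\le\omega^\e_t$ by \eqref{eq:orth}. We assume that
\begin{equation}\label{hyp:nu}
\nu^\e_0\to\nu_0\quad\text{in the duality with }C_c(T^*\M),
\end{equation}
which is always true along a subsequence. Let $d_{\mathscr P}$ be a distance that metrizes the weak convergence of probability measures on $\R^{2n}$.

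\begin{theorem}\label{thm:classical}
Assume \eqref{hyp:nu}.
\begin{enumerate}[(i)]
\item Suppose that $\tr(\one_{H_\e>\Lambda}\,\rho^\e_0)\to0$ for some $\Lambda<\ion$, and that $\omega^\e_0$ converges weakly to a probability measure $\omega_0$ with $\omega_0(\mathcal N)=0$. Then $\pi_\#\nu_0=\omega_0$ and $\nu_0(G_\infty)=1$.
\item Suppose that $\nu_0(G_T)=1$; under the assumptions of (i) this holds for every $T$. Then
\begin{equation}\label{eq:thesis}
\lim_{\e\to0}\sup_{[0,T]}\mathscr D_\e(t)=0,\qquad
\lim_{\e\to0}\sup_{[0,T]}d_{\mathscr P}\bigl(\omega^\e_t,\pi_\#(\Phi_t)_\#\nu_0\bigr)=0.
\end{equation}
Moreover $\int b\,d\nu^\e_t\to\int b\circ\Phi_t\,d\nu_0$ uniformly on $[0,T]$, for every $b\in C_b(T^*\M)$.
\end{enumerate}
\end{theorem}

Part (ii) has no condition on the energy. Under the assumptions of Theorem \ref{thm:BO}, the family $\omega_0^\e$ is tight as $\e\to0$ and its limit points are absolutely continuous (Remark \ref{rem:ac}), so that both theorems apply. They are proved in Section \ref{sec:proofs}, after some examples.

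\section{Examples}

\subsection{T\"oplitz states}

Let $\bar\omega$ be a bounded probability density with compact support in $\Omega\times\R^n$. Let $e(x)$ be a measurable choice of unit vectors with $h(x)e(x)=\lambda(x)e(x)$. With the coherent states $\varphi_{x,p}$ of the Appendix, set
\begin{equation}\label{eq:top}
\rho^\e_0=\int\bar\omega(x,p)\,|\varphi_{x,p}\otimes e(x)\rangle\langle\varphi_{x,p}\otimes e(x)|\,dx\,dp.
\end{equation}

\begin{proposition}
If $\frac12|p|^2+\lambda(x)\le\Lambda_0<\Lambda$ on $\supp\bar\omega$, then \eqref{hyp:op} and \eqref{hyp:tails} hold with $\gamma_0=\frac12$.
\end{proposition}

\begin{proof}
Since $|e\rangle\langle e|\le{\rm Id}$, we have $\rho_0^\e\le\|\bar\omega\|_\infty(2\pi\e)^n$. The tail in $x$ is exponentially small. By scaling, the norm of $|\cdot-X|^{-1}-|\cdot-X'|^{-1}$ in $L^2(\R^3)$ is $C|X-X'|^{1/2}$. Together with $H^2(\R^3)\subset L^\infty(\R^3)$ and \eqref{eq:Hardy}, this gives $\|(h_{\rm el}(x')-h_{\rm el}(x))e(x)\|\le C|x-x'|^{1/2}$. The function $U_s\in L^2_{\rm loc}$ is smooth near $x$, and $\varphi_{x,p}$ is a Gaussian of width $\sqrt\e$ in position and in momentum. Hence
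\[
\bigl\|\bigl(H_\e-\tfrac12|p|^2-\lambda(x)\bigr)\varphi_{x,p}\otimes e(x)\bigr\|\le C\e^{1/4}\qquad\text{on }\supp\bar\omega,
\]
and Chebyshev's inequality bounds the tail in energy.
\end{proof}

\subsection{Pure states}\label{sec:pure}

Let $(x,p)\notin\mathcal N$. Let $\phi_\e\in L^2(\R^n)$ be any unit vectors whose Husimi transforms converge to $\delta_{(x,p)}$, and let $e$ be any unit vector in the range of $\one_{h(x)<\ion-|p|^2/2}$. For the state $\phi_\e\otimes e$ we have $\nu_0=\sum_{\pi m=x}\|P(m)e\|^2\delta_{(m,p)}$, and $\nu_0(G_\infty)=1$ by \eqref{eq:N}. Therefore
\[
\omega^\e_t\to\sum_{\pi m=x}\|P(m)e\|^2\,\delta_{\pi\Phi_t(m,p)}\qquad\text{for all }t\ge0.
\]
This holds for each $(x,p)$ outside a fixed null set, without averaging and whatever the shape of the wave packets.

\subsection{The ground state and the scalar model}

Here we assume $N\le\sum_aZ_a$, so that $U<\Sigma$ on $\Omega$ by Zhislin's theorem \cite{Zh}. Let $\mathcal Z_U$ be the complement in $\R^n$ of the largest open subset of $\Omega$ on which $U$ is real analytic. Part (i) below consists of two properties that were expected in \cite[Remarks 2 and 6]{AFG}. It shows that $U$ satisfies the assumptions of \cite{FLP}. In particular $(p,-\nabla U)$ has a unique regular Lagrangian flow $\Phi^U_t$ \cite[Section 6]{AFFGP}.

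\begin{proposition}\label{prop:ground}
\begin{enumerate}[(i)]
\item The function $U_b=U-U_s$ is bounded, Lipschitz and semiconcave on $\R^n$, so that $\nabla U_b\in BV_{\rm loc}$. The set $\mathcal Z_U$ is Lebesgue negligible.
\item Let $\mathscr H^{n-1}(\mathcal Z_U)=0$. If $\tr(\one_{h>U}\,\rho^\e_0)\to0$ and $\omega^\e_0$ converges weakly to an absolutely continuous probability measure $\omega_0$, then $\mathscr D_\e(t)\to0$ and $\omega^\e_t\to(\Phi^U_t)_\#\omega_0$, locally uniformly in $t\ge0$. No bound on the energy is needed.
\item Let $\mathscr H^{n-1}(\mathcal Z_U)>0$. Then for some $T$ there is a nonempty open subset of $G_T$ whose trajectories satisfy $E=U\circ\pi$ at time $0$ and $E>U\circ\pi$ at time $T$. By Theorem \ref{thm:classical}(ii), ground state wave packets starting there end in an excited state.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) By \eqref{eq:Hardy}, $U_b(x)$ is the infimum of $\langle\phi,h_{\rm el}(x)\phi\rangle$ over the unit vectors with $\|\phi\|_\De\le C$, where $C$ does not depend on $x$. The one-particle densities $\varrho_\phi$ of these vectors are bounded in $L^1\cap C^{1/2}_b$, because $H^2(\R^3;L^2)\subset C_b^{1/2}(\R^3;L^2)$. By Schauder's estimates the potentials $\varrho_\phi*|\cdot|^{-1}$ are bounded in $C_b^2$. So $U_b$ is the infimum of a bounded subset of $C^2_b(\R^n)$, which proves the first assertion.

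Near a point $x\notin\mathcal Z$, Theorem \ref{thm:flow}(i) gives $U=\min_jE_j$ for finitely many charts. If also $x\notin\pi(\X)$, the values $E_j(x)$ are distinct. Hence, near almost every point, there is a chart with
\begin{equation}\label{eq:gs}
E=U,\qquad P=\one_{h=U}.
\end{equation}

(ii) Let $\M_0\subset\M$ be the open set of those elements that are germs of $U$. It is also closed. Indeed, suppose that a chart over $B$ satisfies $E=U$ on a nonempty open set. The set $B\setminus\mathcal Z_U$ is connected, because $\mathscr H^{n-1}(\mathcal Z_U)=0$. So $E=U$ there, and then on $B$. Thus trajectories starting over $\M_0$ stay there. Since $U<\Sigma$, almost all of them start in $G_\infty$, by Theorem \ref{thm:flow}. They run in the region where $U$ is analytic and solutions of \eqref{eq:ODE} are unique, so almost all of them project onto trajectories of $\Phi^U_t$.

Apply \eqref{eq:Bcomm} to $b=\theta(1-P)$, where $\theta$ is a cutoff in a chart satisfying \eqref{eq:gs}. It shows that every limit point of $\nu^\e_0$ coincides with $\omega_0$ over this chart. Such a limit point has mass at most one, so it is the lift of $\omega_0$ to $T^*\M_0$. Now use Theorem \ref{thm:classical}(ii).

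(iii) Take $x\in\mathcal Z_U\setminus\mathcal Z$ and a ball around it on which $U=\min_jE_j$. One of these charts satisfies \eqref{eq:gs} near some point $x'$. Since $U$ is not analytic in the ball, the same chart satisfies $E>U$ near another point $x''$. For large $k$, the trajectory in this chart starting from $(x',k(x''-x'))$ stays over the ball until $T=1/k$, and ends at $x''+O(k^{-2})$. Nearby trajectories behave in the same way.
\end{proof}

\subsection{A smooth potential with no classical limit}

The following construction is suggested by Rellich's example of a smooth symmetric matrix without continuous eigenvectors \cite[II.5.3]{Ka}.

\begin{proposition}\label{prop:counter}
There is a real symmetric $2\times2$ matrix $V\in C^\infty_b(\R)$, with eigenvalues $\pm e^{-1/x^2}$, with the following property. For $H_\e=-\frac{\e^2}2\p_x^2+V$ and for data of the form \eqref{eq:top} with $\bar\omega\in C_c^\infty$ supported in $\{x<0\}$, the measures $\omega^\e_t$ have no limit at $t=2$.
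\end{proposition}

\begin{proof}
Let $a(x)=e^{-1/x^2}$. Let $\eta$ be smooth, with $\eta=1$ on $[0,1]$ and $\eta=0$ on $[2,\infty)$. Given positive numbers with $r_{j+1}\le r_j/2$, set $\theta_k(x)=\pi\sum_{j=1}^k\eta(x/r_j)$ for $x>0$, $\theta_k(x)=0$ for $x\le0$, and
\[
V_k=a\begin{pmatrix}\cos\theta_k&\sin\theta_k\\ \sin\theta_k&-\cos\theta_k\end{pmatrix},\qquad k\ge0.
\]
The matrix $V_k$ is smooth and has a smooth eigenpair $(E_k,u_k)$. It is given by $E_k=a$, $u_k=(1,0)$ for $x\le0$, and by
\[
E_k=(-1)^ka,\qquad u_k=\Bigl(\cos\frac{\theta_k-k\pi}2,\ \sin\frac{\theta_k-k\pi}2\Bigr)\qquad\text{for }x>0.
\]
Take $\bar\omega$ supported in $[-2,-1]\times[3,4]$ and $e=(1,0)$. All trajectories have speed larger than $2$, and cross $x=0$ once, before time $1$. By Remark \ref{rem:smooth}, with $g=-2E_k$ and $w=v$, the measure $\omega^\e_2$ for the potential $V_k$ converges to the image of $\bar\omega$ under the flow of $E_k$. This limit $\omega^{(k)}$ depends only on the parity of $k$. The two limits are different, since the particles are faster in $\{x>0\}$ when $k$ is odd.

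We now choose the parameters inductively. Given $V_k$, take $\e_k<\min(2^{-k},\e_{k-1})$, where $\e_{-1}=1$, such that for this potential $d_{\mathscr P}(\omega_2^{\e_k},\omega^{(k)})\le2^{-k}$. Since $a$ is flat at $0$, we can then take $r_{k+1}$ so small that $\|V_{k+1}-V_k\|_{C^k}\le2^{-k}\e_k^2$. The limit $V=\lim V_k$ is in $C_b^\infty$, and $\|V-V_k\|_\infty\le2\e_k^2$. For $\e=\e_k$ and $t=2$, the propagators of $V$ and $V_k$ differ by at most $4\e_k$. Hence both $\omega^{(0)}$ and $\omega^{(1)}$ are limit points for $V$.
\end{proof}

\section{Proof of the main theorems}\label{sec:proofs}

We first construct charts with polynomial bounds and prove Theorem \ref{thm:flow}. Next we collect three estimates on states of bounded energy, and we build an operator that almost intertwines $K_\e$ and $H_\e$. Theorems \ref{thm:BO} and \ref{thm:classical} follow from two different ways of estimating its error. From now on we write $H$ and $K$ for $H_\e$ and $K_\e$, and $D=-i\e\nabla_x$.

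\subsection{Analytic families of Hermitian matrices}

We use three classical facts.
\begin{itemize}
\item[-] (Rellich \cite[Theorem II.6.1]{Ka}) If a holomorphic matrix function of one variable is Hermitian on the real axis, then its eigenvalues and eigenprojections continue holomorphically to every real point.
\item[-] (\L ojasiewicz \cite[Section 6]{BM}) If $f$ is real analytic near a closed ball and $Y$ is its zero set in the ball, then $|f|\ge c\min(1,\dist(\cdot,Y))^\kappa$ on the ball, for some $c,\kappa>0$.
\item[-] A compact subanalytic set of dimension $k$ is an analytic image of a compact manifold of dimension $k$ \cite[Theorem 0.1]{BM}. Hence, for $r\le1$, its $r$-neighbourhood in $\R^n$ has volume at most $Cr^{n-k}$.
\end{itemize}

\begin{lemma}\label{lem:matrix}
Let $A(z)$ be a $d\times d$ matrix, holomorphic near $x^0\in\R^n$ and Hermitian for real $z$. There are a real ball $B$ centred at $x^0$, a compact set $S\subset\R^n$, a holomorphic function $\Gamma$, and constants $c,\beta\in(0,1]$ and $C,\kappa\ge1$ such that the following holds for $0<r\le1$.
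\begin{enumerate}[(a)]
\item $|\{\dist(\cdot,S)\le r\}|\le Cr^2$ and $|B\cap\{|\Gamma|\le r\}|\le Cr^\beta$.
\item If $x\in B$ and $\dist(x,S)\ge r$, then on the complex ball $\{|z-x|<cr^\kappa\}$ there are holomorphic functions $E_j$ and nonzero matrices $P_j$, real and Hermitian respectively at real points, such that
\begin{equation}\label{eq:dec}
A=\sum_jE_jP_j,\qquad\sum_jP_j=1,\qquad P_jP_k=\delta_{jk}P_j.
\end{equation}
Moreover $\|P_j(z)-P_j(x)\|\le\frac12$, and $|E_j-E_k|\ge c|\Gamma|$ for $j\ne k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $s$ be the largest number of distinct eigenvalues of $A(z)$ in a complex ball around $x^0$, and let $\Gamma=\det(\tr A^{j+k})_{0\le j,k<s}$. This function vanishes where there are fewer than $s$ eigenvalues. Where there are $s$ eigenvalues $E_j$, with multiplicities $n_j$,
\begin{equation}\label{eq:disc}
\Gamma=\prod_jn_j\prod_{j<k}(E_j-E_k)^2.
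\end{equation}
On $\{\Gamma\ne0\}$ the eigenvalues cannot split, so they and their Riesz projections $P_j$ are locally holomorphic. Suppose that they are single valued on a connected open subset of $\{\Gamma\neq0\}$ that meets $\R^n$. Then \eqref{eq:dec} holds there by analytic continuation from the real points, and
\begin{equation}\label{eq:Lag}
P_j=\prod_{k\ne j}\frac{A-E_k}{E_j-E_k},\qquad\text{so that}\qquad\|P_j\|\le C|\Gamma|^{-1/2}.
\end{equation}

Let $q$ be the product of the distinct irreducible factors of the germ of $\Gamma$ at $x^0$, with $q=1$ if $\Gamma(x^0)\ne0$. We take these factors to be Weierstrass polynomials in real linear coordinates. Complex conjugation then permutes them, so $q$ is real at real points. Near $x^0$ we have $|\Gamma|\ge c|q|^\nu$ for some integer $\nu$. The complex set $\{q=0,\ \nabla q=0\}$ is the singular locus of a reduced hypersurface, and has dimension at most $n-2$. Let $B$ be a small ball and let $S$ be the set of real points of this locus in $\bar B$. Then $\dim S\le n-2$. The facts recalled above give (a), and also
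\[
\sigma(x):=|q(x)|+|\nabla q(x)|\ge c\min(1,\dist(x,S))^{\kappa_0}\qquad\text{on }B.
\]
Fix $x\in B\setminus S$ and write $\sigma=\sigma(x)$. We claim that $E_j$ and $P_j$ are holomorphic on $\{|z-x|<c\sigma^2\}$, with $\|P_j\|\le C\sigma^{-\nu}$. Then (b) follows from \eqref{eq:disc} and from Cauchy's estimate for $\nabla P_j$. Let $c_1$ be a small constant, to be fixed below.

If $|q(x)|\ge c_1\sigma^2$, then $|q|\ge c_1\sigma^2/2$ on a complex ball of radius $c\sigma^2$ around $x$. The claim follows from \eqref{eq:Lag}, since a ball is simply connected.

If $|q(x)|<c_1\sigma^2$, then $\alpha:=|\nabla q(x)|\ge\sigma/2$. Choose real orthonormal coordinates $z=(z_1,z')$ centred at $x$, with first axis along $\nabla q(x)$. Put $\varrho=c_2\sigma$. Choosing first $c_2$ and then $c_1$ small, we have
\[
|q(z)-\alpha z_1|\le c_1\sigma^2+C\varrho^2\le\alpha\varrho/4\qquad\text{on }Q=\{|z_1|<\varrho,\ |z'|<\varrho\}.
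\]
Thus $|q|\ge\alpha\varrho/4\ge c\sigma^2$ on $Q'=Q\cap\{|z_1|>\varrho/2\}$. By Rouch\'e's theorem, $q(\cdot,z')$ has exactly one zero in the disc $|z_1|<\varrho$. When $z'$ is real this zero is real, because its conjugate is also a zero. By Rellich's theorem, for real $z'$ the eigenvalues and eigenprojections of $A(\cdot,z')$ are holomorphic on the whole disc.

The fundamental group of $Q'$ is generated by a circle in $\{z'=0\}$. Hence $E_j$ and $P_j$ are single valued on $Q'$, and $\|P_j\|\le C\sigma^{-\nu}$ there by \eqref{eq:Lag}. Their Laurent coefficients in $z_1$ of negative index are holomorphic in $z'$ and vanish for real $z'$. So they vanish identically, and $E_j$, $P_j$ extend to $Q$. The bound persists by the maximum principle, and \eqref{eq:dec} and \eqref{eq:disc} persist by analytic continuation.
\end{proof}

\subsection{Charts of $\M$ and proof of Theorem \ref{thm:flow}}

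\subsubsection{Reduction to a matrix}

Let $x^0\in\Omega$, and suppose that $\lambda<\Sigma(x^0)$ is not an eigenvalue of $h(x^0)$. Let $\V$ be a distortion defined near $x^0$. The operator $\tilde h=\V^{-1}h\V:\De\to\He$ extends holomorphically. Fix a circle through $\lambda$ that surrounds the spectrum of $h(x^0)$ below $\lambda$. For $z$ near $x^0$ the corresponding Riesz projection $\tilde Q(z)$ is holomorphic and has a constant finite rank $d$. If $e_0$ is an isometry from $\C^d$ onto $\Ran\tilde Q(x^0)$, then
\begin{equation}\label{eq:frame}
\tilde e=\tilde Qe_0\,(e_0^*\tilde Qe_0)^{-1/2}
\end{equation}
is holomorphic with values in $\De^d$. At real points it is an isometry onto $\Ran\tilde Q$. In what follows, the adjoint of a holomorphic family $b$ means $z\mapsto b(\bar z)^*$. The matrix $A=\tilde e^*\tilde h\tilde e$ satisfies the assumptions of Lemma \ref{lem:matrix}, and $\tilde h\tilde e=\tilde eA$. The reduced resolvent
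\[
\tilde R(z,E)=(\tilde h(z)-E)^{-1}(1-\tilde Q(z))=\frac1{2\pi i}\oint(\tilde h(z)-\xi)^{-1}\frac{d\xi}{\xi-E}
\]
is holomorphic and bounded from $\He$ to $\De$, for $z$ near $x^0$ and $E$ near $\sigma(A(x^0))$.

Consider a chart with $E<\lambda$ and $u=\V\tilde u$, $\tilde u$ analytic, and write $\tilde u=\tilde eb$. The nonadiabatic couplings are
\[
v_l=(1-P)\p_lu=\V\tilde v_l,\qquad \tilde v_l=(1-\tilde u\tilde u^*)(\p_l+Y_l)\tilde u,
\]
with $Y_l$ as in \eqref{eq:dV}. Define
\begin{equation}\label{eq:gw}
g=\det(A-E+bb^*),\qquad
w_l=\V\bigl[\tilde e\,{\rm adj}(A-E+bb^*)\,\tilde e^*+g\,\tilde R(\cdot,E)\bigr]\tilde v_l,
\end{equation}
where ${\rm adj}$ is the adjugate matrix. The function $g$ is real analytic, and $\V^{-1}w_l$ is real analytic with values in $\De^k$. The projection $bb^*$ commutes with $A$ and annihilates $\tilde e^*\tilde v_l$. Hence
\begin{equation}\label{eq:homol}
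(h-E)w_l=g\,v_l,\qquad \X=\{g=0\}\ \text{in the chart}.
\end{equation}
This construction applies near every point of $\M$.

\begin{lemma}\label{lem:patch}
Let $x^0$ and $\lambda$ be as above. There are a ball $B\subset\Omega$ centred at $x^0$, a compact set $S$, and constants $d,c,C,\beta,\kappa$ with the following properties. On $B$ we have $\lambda<\Sigma$, $\lambda\notin\sigma(h)$ and ${\rm rank}\,\one_{h<\lambda}=d$. For $0<r\le1$,
\begin{equation}\label{eq:tube}
|\{\dist(\cdot,S)\le r\}|\le Cr^2.
\end{equation}
If $x\in B$, $\dist(x,S)\ge r$ and $0<\ell\le cr^\kappa$, then $\pi^{-1}(B(x,\ell))\cap\{E<\lambda\}$ is a disjoint union of at most $d$ charts over $B(x,\ell)$, whose projections add up to $\one_{h<\lambda}$. In each of them \eqref{eq:homol} holds, and
\begin{equation}\label{eq:bounds}
\begin{aligned}
\|\p^\alpha u\|+\ell\|\p^\alpha w_l\|&\le C\ell^{-|\alpha|}&&\text{for }|\alpha|\le2,\\
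|\p^\alpha E|+|\p^\alpha g|+\ell\|\p^\alpha\A_l\|&\le C_\alpha\ell^{-|\alpha|}&&\text{for all }\alpha,\\
|\{|g|\le s\}|&\le Cs^\beta&&\text{for }0<s\le1.
\end{aligned}
\end{equation}
\end{lemma}

We call $(B,\lambda,S)$ a \emph{patch}.

\begin{proof}
Apply Lemma \ref{lem:matrix} to $A$, and halve the radius of $B$. Formula \eqref{eq:frame}, applied to $P_j$ at the point $x$, gives a bounded holomorphic frame $b_j$ of $\Ran P_j$ on the complex ball in (b). The pairs $(E_j,\V\tilde eb_j)$ are charts, and they are disjoint, because $\Gamma\ne0$ on a dense set. Their projections add up to $\one_{h<\lambda}$. By \eqref{eq:orth} there are no other points of $\M$ over the ball with $E<\lambda$. After decreasing $c$, the first two lines of \eqref{eq:bounds} follow from \eqref{eq:gw}, Cauchy's estimates and \eqref{eq:dV}. Finally $g=\prod_{k\ne j}(E_k-E_j)^{n_k}$, so that $|g|\ge c|\Gamma|^d$. This gives the last line, with a smaller $\beta$.
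\end{proof}

\subsubsection{Proof of Theorem \ref{thm:flow}}

For each rational $\lambda$, cover the open set $\{x\in\Omega:\lambda<\Sigma(x),\ \lambda\notin\sigma(h(x))\}$ by countably many patches $(B,\lambda,S)$. Let $\mathcal Z$ be the union of $\R^n\setminus\Omega$ and of all these sets $S$. By \eqref{eq:tube}, $\mathscr H^{n-1}(\mathcal Z)=0$, and (i) follows from Lemma \ref{lem:patch}.

By \eqref{eq:homol}, $\X$ is locally the zero set of an analytic function which is nonzero on a dense set. So it is closed and negligible. Trajectories are analytic in time. Hence the set of accumulation points of the crossing times is open and closed in $[0,T]$. It does not contain $0$ if the trajectory starts in $G_T$, so it is empty. This proves (ii).

For (iii), fix a patch of our countable family and an integer $k$, and set
\[
\Psi(m,p)=\frac{\one_{\{\pi m\in B,\ E(m)<\lambda,\ |p|\le k\}}}{\dist(\pi m,S)}.
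\]
At most $d$ points with $E<\lambda$ lie over a point of $B$. So $\Psi\in L^1(T^*\M)$ by \eqref{eq:tube}. The map $\Phi_t$ is injective and preserves the measure on its domain. If $t_*(\zeta)$ denotes the lifespan, it follows that
\[
\int_{T^*\M}\int_0^{\min(k,t_*(\zeta))}\Psi(\Phi_t\zeta)\,dt\,d\zeta\le k\|\Psi\|_{L^1}.
\]
Thus for almost every $\zeta$ the inner integral is finite, for all patches of the family and all $k$.

Take such a $\zeta$ with $t_*<\infty$. Energy is conserved and $E\ge U_s-C$. So $p(t)$ is bounded, and $x(t)=\pi m(t)$ converges to some $x_*\in\Omega$. Suppose that $\liminf E(m(t))<\Sigma(x_*)$. Choose a rational $\lambda\notin\sigma(h(x_*))$ between these two numbers, and a patch $(B,\lambda,S)$ of the family with $x_*\in B$. Since $E\ne\lambda$ over $B$, we have $E(m(t))<\lambda$ for all $t$ near $t_*$. If $x_*\in S$, then $\dist(x(t),S)\le k(t_*-t)$ for large $k$, and the inner integral diverges. So $x_*\notin S$. By Lemma \ref{lem:patch}, $m(t)$ eventually stays in one chart over a ball centred at $x_*$. The trajectory then extends beyond $t_*$, which is a contradiction. Since $E<\Sigma$, we conclude that $E(m(t))\to\Sigma(x_*)$. This cannot happen when $\mathcal H<\ion$. \qed

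\subsection{Basic estimates}

Fix $\Lambda$ and set $\Pi=\one_{H\le\Lambda}$. We use repeatedly that $\frac12\|D\psi\|^2\le\langle\psi,(H+C)\psi\rangle$.

\subsubsection{Localization of the electronic energy}

Let $\Lambda<\Lambda'<\Lambda_1$. Let $F:\R\to[0,1]$ be smooth, equal to $0$ below $\Lambda'$ and to $1$ above $\Lambda_1$. The operator $F(h(x))$ is the identity where $U_s(x)$ is large, and $\nabla U_s$ is bounded elsewhere. By \eqref{eq:Hardy} and the Helffer--Sj\"ostrand formula, $x\mapsto F(h(x))$ is therefore Lipschitz on $\R^n$ in operator norm.

\begin{lemma}\label{lem:energy}
$\|\one_{h\ge\Lambda_1}\Pi\|\le\|F(h)\Pi\|\le C\e$.
\end{lemma}

\begin{proof}
The operator $H'=H+(\Lambda'-h)_+$ has the same domain as $H$, and $H'\ge\Lambda'$. Take unit vectors $\phi$ and $\psi=\Pi\psi$, and set $\phi_s=e^{-sH'}\phi$ and $\psi_s=e^{sH}\psi$. The operator $F=F(h)$ commutes with $h$, and $(\Lambda'-h)_+F=0$. Hence
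\[
-\frac d{ds}\langle\phi_s,F\psi_s\rangle=\frac{\e^2}2\Bigl(\langle\nabla\phi_s,(\nabla F)\psi_s\rangle-\langle(\nabla F)\phi_s,\nabla\psi_s\rangle\Bigr).
\]
We have $\|\phi_s\|+\|D\phi_s\|\le C(1+s^{-1/2})e^{-s\Lambda'}$ and $\|\psi_s\|+\|D\psi_s\|\le Ce^{s\Lambda}$. Integrating over $s>0$ gives $|\langle\phi,F\psi\rangle|\le C\e$.
\end{proof}

\subsubsection{Tightness in space}

The next lemma is a simple maximal velocity estimate; compare \cite{APSS}.

\begin{lemma}\label{lem:speed}
There is $c_0\ge1$ such that, for $\psi=\Pi\psi$ and all $t$,
\[
\|\one_{|x|\ge R_0+2+c_0|t|}\,e^{-itH/\e}\psi\|^2\le\|\one_{|x|\ge R_0}\psi\|^2+C\e|t|\,\|\psi\|^2.
\]
\end{lemma}

\begin{proof}
Let $\eta\in C^2_b(\R^n)$, $\Pi'=\one_{H>\Lambda+1}$ and $X=\Pi'\eta\Pi$. Then $X'=HX-XH=\Pi'[H,\eta]\Pi$ is $O(\e)$. So are $X=\int_0^\infty e^{-sH}X'e^{sH}ds$, $HX$ and $DX$. Since $D(1-\Pi')$ is bounded, we get
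\begin{equation}\label{eq:speed}
\|D(\eta\psi)\|\le c_0\|\eta\psi\|+C\e\|\eta\|_{C^2}\|\psi\|.
\end{equation}
Take a real $\xi\in C_c^\infty(0,1)$ with $\int\xi^2=1$. For $t\ge0$ let $s_t(x)=\langle x\rangle-R_0-1-c_0t$, $\eta_t=\xi(s_t)$ and $\theta_t=\int_{-\infty}^{s_t}\xi^2$. With $\psi_t=e^{-itH/\e}\psi$, \eqref{eq:speed} gives
\[
\frac d{dt}\langle\psi_t,\theta_t\psi_t\rangle=-c_0\|\eta_t\psi_t\|^2+{\rm Re}\,\bigl\langle\eta_t\psi_t,\nabla\langle x\rangle\cdot D(\eta_t\psi_t)\bigr\rangle\le C\e\|\psi\|^2.
\]
Integrate in time. Negative times are treated in the same way.
\end{proof}

\subsubsection{Consequences of \eqref{hyp:op}}

We call a sequence $(\psi_j)$ in a Hilbert space \emph{suborthonormal} if $\|\sum c_j\psi_j\|^2\le\sum|c_j|^2$ for all finite sums. Contractions preserve this property.

\begin{lemma}\label{lem:density}
Let $0\le\mu_j\le C_0\e^n$.
\begin{enumerate}[(a)]
\item Let $(\psi_j)$ be suborthonormal in $\Ran\Pi$. Then, for almost every $x$ and every orthogonal projection $Q$ on $\He$,
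\[
\sum_j\mu_j\|Q\psi_j(x)\|^2\le C\,{\rm rank}\,Q.
\]
\item Let $(f_j)$ be suborthonormal in $\Ran\one_{K\le L}$, $L\ge1$. Consider a chart over $B(x,\ell)$ that satisfies \eqref{eq:bounds}, with $\e\le\ell/4$. Then, over $\bar B(x,\ell/2)$,
\[
\sum_j\mu_j|D^\alpha f_j|^2\le CL^{2n}\qquad\text{for }|\alpha|\le2.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Since $h\ge-C$, Trotter's formula gives
\[
\|(e^{-H}\phi)(x)\|_\He\le C\bigl(e^{\e^2\Delta/2}\|\phi(\cdot)\|_\He\bigr)(x)\le C\e^{-n/2}\|\phi\|\qquad\text{for a.e. }x.
\]
Take $\phi=e^H\sum c_j\psi_j$ with rational coefficients. We obtain $\|\sum c_j\psi_j(x)\|\le C\e^{-n/2}\|c\|_{\ell^2}$ for all finite sequences $c$, outside a null set that does not depend on $c$. By duality, $\sum_j|\langle e,\psi_j(x)\rangle|^2\le C\e^{-n}$ for every unit vector $e\in\He$. Sum over a basis of $\Ran Q$.

(b) Rescale a ball of radius $\e$ around the given point to unit size. By \eqref{eq:bounds}, $K$ becomes $-\frac12\Delta$ plus lower order terms whose coefficients are uniformly bounded in every $C^k$. By interior elliptic regularity and Sobolev's inequality, at the centre of the ball we have
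\[
|D^\alpha f|\le C\e^{-n/2}\sum_{k\le n}\|K^kf\|\le C\e^{-n/2}L^n\|f\|\qquad\text{for }f\in\Ran\one_{K\le L}.
\]
Conclude by duality, as in (a).
\end{proof}

\subsection{An approximate intertwining operator}

Let $\chi=\sum_\iota\vartheta_\iota$ be a finite sum of nonnegative smooth functions on $\M$, each compactly supported in a chart in which \eqref{eq:homol} holds. In a chart we identify sections of $\mathcal E$ with $\C^k$-valued functions. For $\delta\in(0,1]$ and a smooth section $f$ we set
\[
If=J(\chi f)+\e Wf,\qquad Wf=i\sum_\iota\vartheta_\iota\frac{g}{g^2+\delta^2}\,w\cdot Df,\qquad\tau_\delta=\frac{\delta^2}{g^2+\delta^2}.
\]
Here and below, each term of a sum over $\iota$ is computed in its own chart and regarded as an $\He$-valued function on $\R^n$. By \eqref{eq:dV}, $If$ belongs to the domain of $H$.

\begin{lemma}\label{lem:inter}
We have
\begin{equation}\label{eq:inter}
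\frac i\e(HI-IK)f=\frac i\e J[K,\chi]f+\sum_\iota\vartheta_\iota\tau_\delta\,v\cdot Df+\e\sum_\iota\sum_{|\alpha|\le2}b_{\iota,\alpha}D^\alpha f.
\end{equation}
The coefficients $b_{\iota,\alpha}$ are supported in $\supp\vartheta_\iota$ and are bounded uniformly in $\e$. If the chart satisfies \eqref{eq:bounds} and $|\p^\alpha\vartheta_\iota|\le C\ell^{-|\alpha|}$ for $|\alpha|\le2$, then $\|b_{\iota,\alpha}\|\le C(\ell\delta)^{-4}$.
\end{lemma}

\begin{proof}
In a chart, $K=\frac12D^2+E+\e K_1$ with $K_1=-i\A\cdot D-\frac\e2({\rm div}\A+\A\cdot\A)$. Since $hu=Eu$ and $\p_lu=u\A_l+v_l$, a section $f'$ supported in the chart satisfies
\begin{equation}\label{eq:HJ}
(HJ-JK)f'=-i\e\,v\cdot Df'-\frac{\e^2}2\bigl(\Delta u-u({\rm div}\A+\A\cdot\A)\bigr)f'.
\end{equation}
Put $w^\delta_l=\vartheta_\iota\,g(g^2+\delta^2)^{-1}w_l$. Then
\begin{align*}
H(w_l^\delta D_lf)-w_l^\delta D_lKf={}&(h-E)w_l^\delta D_lf-i\e\nabla w_l^\delta\cdot DD_lf-\frac{\e^2}2(\Delta w_l^\delta)D_lf\\
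&+i\e(\p_lE)w_l^\delta f-\e w_l^\delta D_lK_1f.
\end{align*}
By \eqref{eq:homol}, $(h-E)w^\delta_l=\vartheta_\iota(1-\tau_\delta)v_l$. Now write
\[
HI-IK=J[K,\chi]+\sum_\iota(HJ-JK)\vartheta_\iota+\e(HW-WK),
\]
and use \eqref{eq:HJ} with $f'=\vartheta_\iota f$. The terms of order $\e$ in the last two summands add up to $-i\e\sum_\iota\vartheta_\iota\tau_\delta\,v\cdot Df$. This is \eqref{eq:inter}. The last assertion follows from \eqref{eq:bounds}, which gives $\|\p^\alpha w_l^\delta\|\le C(\ell\delta)^{-1-|\alpha|}$ for $|\alpha|\le2$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:BO}}

Since $\mathscr D_\e\le2$, we may assume that $\e$ is small, and also that $\gamma_0\le1$. Write $\rho^\e_0=\sum\mu_j|\phi_j\rangle\langle\phi_j|$ with $(\phi_j)$ orthonormal, so that $\mu_j\le C_0\e^n$. For sequences of vectors set
\[
\tp{\psi}{\psi'}=\sum_j\mu_j\langle\psi_j,\psi_j'\rangle,\qquad\tn\psi^2=\tp\psi\psi.
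\]
Operators act on sequences term by term. Thus $\mathscr D_\e(t)=\tn{\mathcal R_t\phi}$. Let $\psi=\Pi\phi$ and $\psi_t=e^{-itH/\e}\psi$. These sequences are suborthonormal. Fix $T$ and put $R=R_0+2+c_0T$. By \eqref{hyp:tails} and Lemma \ref{lem:speed},
\begin{equation}\label{eq:eta}
\eta:=\tn{\phi-\psi}+\sup_{|t|\le T}\tn{\one_{|x|\ge R}\psi_t}\le CR\,\e^{\gamma_0/2}.
\end{equation}

\medskip\noindent\textit{Step 1: the cutoff.}
Fix $\Lambda<\Lambda_1<\Lambda_2<\ion$, with $\Lambda_2<\dis$ in case (ii). The set $\mathcal C=\{x\in\Omega:|x|\le2R,\ U(x)\le\Lambda_2\}$ is compact. Cover it by finitely many patches with $\lambda>\Lambda_2$, and let $S$ be the union of their singular sets.

In case (i) all constants below may depend on $T$. In case (ii) they do not, for the following reason. The set $\{U\le\Lambda_2\}$ is compact modulo simultaneous translations of the nuclei, and such a translation conjugates $h$ by a translation of the electrons. So we can cover $\mathcal C$ by at most $CR^3$ translates of a fixed finite family of patches. Translated patches have the same constants in Lemma \ref{lem:patch}.

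Let $r\in(0,\frac13)$, and let $\ell=cr^\kappa\le r$ be admissible for all these patches. In both cases,
\begin{equation}\label{eq:tube2}
|\{\dist(\cdot,S)\le3r\}|\le CR^nr^2.
\end{equation}
Define on $\M$
\[
\chi(m)=\chi_S(\pi m)\,\chi_R(\pi m)\,\chi_E(E(m)),
\]
with three smooth factors that take values in $[0,1]$:
\begin{itemize}
\item[-] $\chi_S=0$ where $\dist(\cdot,S)\le r$, $\chi_S=1$ where $\dist(\cdot,S)\ge3r$, and $|\p^\alpha\chi_S|\le C_\alpha r^{-|\alpha|}$;
\item[-] $\chi_R=1$ for $|x|\le R$, $\chi_R=0$ for $|x|\ge2R$, and $|\p^\alpha\chi_R|\le C_\alpha$;
\item[-] $\chi_E=1$ below $\Lambda_1$ and $\chi_E=0$ above $\Lambda_2$.
\end{itemize}
Take a lattice partition of unity of $\R^n$ at scale $\ell$, with supports of diameter at most $\ell/2$. For each support that meets $\mathcal C\cap\{\dist(\cdot,S)\ge r\}$, apply Lemma \ref{lem:patch} at a point of the intersection. Multiplying $\chi$ by the partition and restricting to each chart, we get $\chi=\sum_\iota\vartheta_\iota$. There are at most $CR^n\ell^{-n}$ terms, their projected supports have bounded overlap, and $|\p^\alpha\vartheta_\iota|\le C\ell^{-|\alpha|}$ for $|\alpha|\le2$. Each $\vartheta_\iota$ is supported over the half ball of a chart that satisfies \eqref{eq:bounds}. In particular $\chi$ has compact support. We shall choose $r$ so that $\e\le\ell/4$.

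\medskip\noindent\textit{Step 2: the initial datum on $\M$.}
By Theorem \ref{thm:flow}(i), $Q=J\chi J^*$ is the multiplication by $\chi_S\chi_R\chi_E(h)$. For $|x|\le R$ the rank of $\one_{h(x)<\Lambda_1}$ is bounded. So Lemma \ref{lem:energy}, \eqref{eq:eta}, Lemma \ref{lem:density}(a) and \eqref{eq:tube2} give
\[
\tn{\psi-Q\psi}\le C(\e+\eta+R^nr).
\]
In a chart, $J^*\psi_j=u^*\psi_j$. So $\chi J^*\psi_j$ is an $H^1$ section with compact support, and it lies in the form domain of $K$. By \eqref{eq:bounds} and $\e\le\ell$,
\[
|\e\nabla^B(\chi J^*\psi_j)|(m)\le C\bigl(\|D\psi_j(\pi m)\|+\|\psi_j(\pi m)\|\bigr).
\]
The number of points of $\supp\chi$ in a fibre is bounded, and $E\le\Lambda_2$ there. Hence the quadratic form of $K$ at $\chi J^*\psi_j$ is bounded by a constant. For $L\ge1$ set
\[
f=\one_{K\le L}\,\chi J^*\psi,\qquad f_t=e^{-itK/\e}f.
\]
These are suborthonormal sequences of smooth sections. Since $E$ is bounded below, the spectral theorem gives $\tn{f-\chi J^*\psi}\le CL^{-1/2}$ and
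\begin{equation}\label{eq:kin}
\sup_t\tn{\e\nabla^Bf_t}\le C.
\end{equation}
Using $J\chi^2J^*=Q^2$, we obtain
\begin{equation}\label{eq:init}
\tn{f-J^*\psi}+\tn{J\chi f-\psi}\le C(\e+\eta+R^nr+L^{-1/2}).
\end{equation}

\medskip\noindent\textit{Step 3: the overlap of the two evolutions.}
We have
\[
\frac d{dt}\tp{\psi_t}{If_t}=\tp{\psi_t}{\tfrac i\e(HI-IK)f_t}.
\]
We estimate the contributions of the terms in \eqref{eq:inter} for $|t|\le T$. First,
\[
\tfrac i\e[K,\chi]=\nabla\chi\cdot(-i\e\nabla^B)-\tfrac{i\e}2\Delta\chi,
\]
and the term with $\Delta\chi$ contributes at most $C\e\ell^{-2}$. The gradient of $\chi$ has three parts. The part with $\nabla\chi_R$ lives in $\{|x|\ge R\}$, and contributes at most $C\eta$ by \eqref{eq:kin}. The part with $\chi_E'(E)\nabla E$ lives in $\{E\ge\Lambda_1\}$, and contributes at most $C\e\ell^{-1}$ by Lemma \ref{lem:energy} and \eqref{eq:kin}. For the part with $\nabla\chi_S$ we use the Cauchy--Schwarz inequality in $j$ and both parts of Lemma \ref{lem:density}. With \eqref{eq:tube2}, they bound it by
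\[
\int_{\supp\chi}|\nabla\chi_S|\Bigl(\sum_j\mu_j\|P\psi_{j,t}\|^2\Bigr)^{1/2}\Bigl(\sum_j\mu_j|\e\nabla^Bf_{j,t}|^2\Bigr)^{1/2}dm\le CL^nR^nr.
\]

Next, $\tau_\delta\le\delta+\one_{|g|\le\sqrt\delta}$. So the integral of $\tau_\delta$ over a chart is at most $C\delta^{\beta/2}$. Each $v_l$ has bounded rank and norm at most $C/\ell$. By Lemma \ref{lem:density} again, the second term of \eqref{eq:inter} contributes at most $CL^nR^n\ell^{-n-1}\delta^{\beta/2}$.

Finally, by Lemma \ref{lem:density}(b) and the bounded overlap, the last term of \eqref{eq:inter} has norm $\tn\cdot$ at most $CL^nR^n\e(\ell\delta)^{-4}$. The same bound holds for $\e Wf_t$.

We integrate in time and use \eqref{eq:eta} and \eqref{eq:init}. For $|t|\le T$ this gives
\[
{\rm Re}\,\tp{\psi_t}{J\chi f_t}\ge1-\Theta,
\]
where
\[
\Theta=C(1+T)\Bigl[\eta+L^{-1/2}+L^nR^n\bigl(r+\ell^{-n-1}\delta^{\beta/2}+\e(\ell\delta)^{-4}\bigr)\Bigr].
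\]

\medskip\noindent\textit{Step 4: conclusion.}
Suppose that $\Theta\le1$. Since $\tn{\psi_t}\le1$ and $\tn{f_t}\le1$, we get $\tn{\psi_t-J\chi f_t}^2\le2\Theta$ and $\tn{\chi f_t}\ge1-\Theta$. As $(1-\chi)^2\le1-\chi^2$, it follows that $\tn{(1-\chi)f_t}^2\le2\Theta$. Hence
\[
\mathscr D_\e(t)\le2\tn{\phi-\psi}+\tn{\psi_t-Jf_t}+\tn{f-J^*\psi}\le C\sqrt\Theta.
\]
The bound $\mathscr D_\e(t)\le C\sqrt\Theta$ is trivial if $\Theta>1$. Now choose
\[
L=r^{-1/(2n)},\qquad\delta=(r\ell^{n+1})^{2/\beta},\qquad r=\e^{\gamma_1}.
\]
Then $\ell\delta$ is a constant times a fixed power of $r$. If $\gamma_1>0$ is small enough, we have $\e(\ell\delta)^{-4}\le r$ and $\e\le\ell/4$ for all small $\e$. With \eqref{eq:eta} we conclude that, for some $\gamma_2>0$,
\[
\sup_{|t|\le T}\mathscr D_\e(t)^2\le C(1+T)^{n+1}\e^{\gamma_2}.
\]
This proves (i). In case (ii), $C$ and $\gamma_2$ do not depend on $T$. Since $\mathscr D_\e\le2$, we have
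\[
\mathscr D_\e(t)\le2\,\mathscr D_\e(t)^{2/(n+1)}\le C(1+|t|)\,\e^{\gamma_2/(n+1)}.
\]
This proves (ii). \qed

\subsection{Proof of Theorem \ref{thm:classical}}\label{sec:last}

We use the quantization $\Op$ on $\M$ described in the Appendix. For $a\in C^\infty_c(G_T)$ and $t\in[0,T]$, let $a_t$ be $a\circ\Phi_{-t}$ on $\Phi_t(G_T)$ and zero elsewhere. These functions form a bounded subset of $C_c^\infty(T^*\M)$. By \eqref{eq:Q3},
\begin{equation}\label{eq:transport}
\p_t\Op(a_t)+\tfrac i\e[K,\Op(a_t)]=O(\e).
\end{equation}
Integrating gives Egorov's theorem,
\begin{equation}\label{eq:Egorov}
e^{itK/\e}\Op(a_t)e^{-itK/\e}=\Op(a)+O(\e),
\end{equation}
uniformly for $t\in[0,T]$ and for $a$ in bounded subsets of $C_c^\infty(G_T)$.

\subsubsection{Passage through the crossing set}

\begin{lemma}\label{lem:micro}
For every real $a\in C_c^\infty(G_T)$, $\ \sup_{[0,T]}\|\mathcal R_tJ\Op(a)\|\to0$ as $\e\to0$.
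\end{lemma}

\begin{proof}
Let $\|f\|=1$, $f_t=e^{-itK/\e}f$ and $F_t=\Op(a_t)f_t$. The sections $F_t$ are smooth and supported in a fixed compact set. Choose $\chi=\sum\vartheta_\iota$ equal to one near this set, so that $[K,\chi]F_t=0$. In each chart $D^\alpha F_t=O(1)$ in $L^2$. By \eqref{eq:transport}, $(\p_t+\frac i\e K)F_t$ is $O(\e)$, and this remains true after applying $D$. Lemma \ref{lem:inter} gives
\[
\bigl(\p_t+\tfrac i\e H\bigr)IF_t=\sum_\iota\vartheta_\iota\tau_\delta\,v\cdot DF_t+O_\delta(\e).
\]
Moreover $IF_t=Je^{-itK/\e}\Op(a)f+O_\delta(\e)$ by \eqref{eq:Egorov}. By Duhamel's formula,
\[
\|\mathcal R_tJ\Op(a)f\|\le C\sum_\iota\Bigl(\int_0^T\|\vartheta_\iota\tau_\delta DF_s\|^2ds\Bigr)^{1/2}+O_\delta(\e),
\]
where $C$ does not depend on $\delta$. By \eqref{eq:Q1}, \eqref{eq:Q2} and \eqref{eq:Egorov}, the integral equals $\langle f,\Op(c_{\iota,\delta})f\rangle+O_\delta(\e)$, with
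\[
c_{\iota,\delta}=a^2\int_0^T\bigl(\vartheta_\iota^2\tau_\delta^2|p|^2\bigr)\circ\Phi_s\,ds.
\]
All these errors are uniform in $f$. Hence
\[
\limsup_{\e\to0}\sup_{[0,T]}\|\mathcal R_tJ\Op(a)\|\le C\sum_\iota(\sup c_{\iota,\delta})^{1/2}.
\]
Outside $\X$, $\tau_\delta$ decreases to zero as $\delta\downarrow0$. By Theorem \ref{thm:flow}(ii), $c_{\iota,\delta}$ decreases to zero at every point of $\supp a$. The convergence is uniform by Dini's theorem.
\end{proof}

\subsubsection{Proof of (ii)}

Given $\eta>0$, choose $a\in C_c^\infty(G_T)$ with $0\le a\le1$ and $\int a\,d\nu_0\ge1-\eta$. Put $Q=J\Op(a)J^*$. By \eqref{eq:Q1} and \eqref{eq:Hus},
\[
\|(1-Q)(\rho^\e_0)^{1/2}\|_{\rm HS}^2\to1-\int(2a-a^2)\,d\nu_0\le\eta.
\]
Since $\|\mathcal R_t\|\le2$, Lemma \ref{lem:micro} gives $\limsup_{\e\to0}\sup_{[0,T]}\mathscr D_\e(t)\le2\sqrt\eta$. This proves the first limit in \eqref{eq:thesis}.

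Let $b$ be smooth on $T^*\M$, with $0\le b\le1$. We use \eqref{eq:Hus}, the limit just proved, and \eqref{eq:Egorov}. Uniformly in $t$,
\begin{align*}
\int b\,d\nu^\e_t\ge\int ba_t\,d\nu^\e_t&=\tr\bigl(\Op(ba_t)\,e^{-itK/\e}J^*\rho^\e_0Je^{itK/\e}\bigr)+o(1)\\
&=\int(b\circ\Phi_t)\,a\,d\nu_0+o(1)\ge\int b\circ\Phi_t\,d\nu_0-\eta+o(1).
\end{align*}
The same holds for $1-b$, and $\nu^\e_t$ has mass at most one. Hence $\int b\,d\nu^\e_t\to\int b\circ\Phi_t\,d\nu_0$ uniformly. By linearity and uniform approximation this extends to all $b\in C_b(T^*\M)$. The choice $b=1$ shows that the mass of the nonnegative measure $\omega^\e_t-\pi_\#\nu^\e_t$ tends to zero uniformly. Since $t\mapsto\pi_\#(\Phi_t)_\#\nu_0$ is weakly continuous, the second limit in \eqref{eq:thesis} follows.

\begin{remark}\label{rem:smooth}
In this proof of (ii), analyticity served only to provide \eqref{eq:homol}, the regularity of $u$ and $w$, and the fact that trajectories spend zero time in $\{g=0\}$. So (ii) also holds for a matrix potential in $C_b^\infty(\R^n)$, with $\M=\R^n$ the sheet of one smooth eigenpair $(E,u)$, provided that \eqref{eq:homol} has a smooth solution $(g,w)$ with this last property.
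\end{remark}

\subsubsection{Proof of (i)}

Take $\Lambda_1\in(\Lambda,\ion)$. By Lemma \ref{lem:energy}, $\|F(h)(\rho^\e_0)^{1/2}\|_{\rm HS}\to0$. Since $F(h)$ is Lipschitz, \eqref{eq:Bcomm} gives
\begin{equation}\label{eq:low}
\int\tr\bigl(\one_{h(x)\ge\Lambda_1}\tilde W_\e\rho^\e_0(x,p)\bigr)\,dx\,dp\to0.
\end{equation}
By Theorem \ref{thm:flow}(i), each $x\notin\mathcal Z$ is the centre of a ball $B$ over which the projections of finitely many charts add up to at least $\one_{h<\Lambda_1}$. Test with a nonnegative function in $C_c(B\times\R^n)$ and with its lifts to these charts. By \eqref{eq:low} we get $\pi_\#\nu_0\ge\omega_0$ on $B\times\R^n$. Since $\omega_0(\mathcal Z\times\R^n)=0$ and $\nu_0$ has mass at most one, $\pi_\#\nu_0=\omega_0$.

We claim that $\nu_0$ is supported in $\{\mathcal H\le\Lambda\}$. Let $\mathcal H(\zeta)=\Lambda+2s$ with $s>0$, and let $a\in C_c^\infty$ be real and supported close to $\zeta$. There is a real $c\in C_c^\infty$ with $|c|\le s$ and $c=\mathcal H-\mathcal H(\zeta)$ on $\supp a$. Set $X=\Pi J\Op(a)$. By \eqref{eq:HJ}, \eqref{eq:Q1} and \eqref{eq:Q2},
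\[
(H-\mathcal H(\zeta))X=X\Op(c)+O(\e).
\]
Hence $2s\|X\|\le(s+o(1))\|X\|+O(\e)$, and so $\|X\|\to0$. Since $\tr((1-\Pi)\rho^\e_0)\to0$, \eqref{eq:Hus} gives $\int a\,d\nu_0=0$, as claimed.

Finally, by \eqref{eq:N}, $\nu_0(\{\mathcal H\le\Lambda\}\setminus G_\infty)\le\omega_0(\mathcal N)=0$. Therefore $\nu_0(G_\infty)=1$. \qed

\begin{remark}\label{rem:ac}
Under \eqref{hyp:tails}, the family $\omega^\e_0$ is tight as $\e\to0$, because the kinetic energy is bounded on $\Ran\Pi$. Under \eqref{hyp:op} we have $\tilde W_\e\rho^\e_0\le C\,{\rm Id}$. The rank of $\one_{h(x)<\Lambda_1}$ is locally bounded on $\R^n$ when $\Lambda_1<\ion$. So \eqref{eq:low} shows that every limit point of $\omega^\e_0$ has a locally bounded density.
\end{remark}

\appendix
\section{Notations and standard tools}

\paragraph{Distortions.}
The following facts are due to Hunziker \cite{Hu}. Conjugation by $\V(x)$ turns $\Delta_y$ into a second order operator whose coefficients are holomorphic in $x$ with values in $C_b^\infty$. It turns each Coulomb term into $|F_x(y)-F_x(y')|^{-1}$, where $y'$ is an electron position or one of the points $X^0_a$. This is $|y-y'|^{-1}$ times a bounded holomorphic function of $x$, provided that $\sum_a\|\nabla\theta_a\|_\infty|X_a-X^0_a|$ is small, which we always assume. Hence $\V^{-1}h\V$ is holomorphic with values in the bounded operators from $\De$ to $\He$.

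By the chain rule, $\p_l\V\phi=\V Y_l\phi$ for $\phi\in\He\cap H^1$. Here $Y_l(x)$ is a first order differential operator in $y$, with coefficients holomorphic in $x$ with values in $C^\infty_b$. So if $\tilde u$ is analytic with values in $\De$, then $\V\tilde u$ is continuous with values in $\De$ and of class $C^2$ with values in $\He$, and
\begin{equation}\label{eq:dV}
\p^\alpha(\V\tilde u)=\V(\p+Y)^\alpha\tilde u,\qquad|\alpha|\le2.
\end{equation}
In particular $\A_l=\tilde u^*(\p_l+Y_l)\tilde u$ is analytic. The transition matrix $\mathsf g=u^*u'$ between two charts is $C^2$ and solves $\p_l\mathsf g=\mathsf g\A'_l-\A_l\mathsf g$. It is therefore smooth, even if the two charts use different distortions. This defines the smooth structure of $\mathcal E$.

\paragraph{Husimi transform.}
Let $\varphi_{x,p}(x')=(\pi\e)^{-n/4}e^{-|x'-x|^2/2\e}e^{ip\cdot x'/\e}$. The map
\[
\mathcal B\psi(x,p)=(2\pi\e)^{-n/2}\int\overline{\varphi_{x,p}(x')}\,\psi(x')\,dx'
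\]
is an isometry from $L^2(\R^n;\He)$ to $L^2(\R^{2n};\He)$. For $\rho=\sum\mu_j|\psi_j\rangle\langle\psi_j|$ we set
\[
\tilde W_\e\rho(x,p)=\sum_j\mu_j\,|\mathcal B\psi_j(x,p)\rangle\langle\mathcal B\psi_j(x,p)|.
\]
If $b(x)$ is a bounded Lipschitz operator-valued function, Plancherel's theorem in $p$ gives
\begin{equation}\label{eq:Bcomm}
\|\mathcal Bb-b\mathcal B\|\le C\sqrt\e\,{\rm Lip}(b).
\end{equation}

\paragraph{Quantization on $\M$.}
Fix a locally finite partition of unity $\sum\theta_i^2=1$ on $\M$, with each $\theta_i$ compactly supported in a chart. Let $\theta_i'$ be a cutoff in the same chart, equal to one near $\supp\theta_i$. For real scalar $a\in C_c^\infty(T^*\M)$ set
\[
\Op(a)=\sum_i\theta_i\Op^w_\e(\theta_i'a)\,\theta_i,
\]
where $\Op^w_\e$ is the semiclassical Weyl quantization in the chart. This operator is self-adjoint. Its range consists of smooth sections supported in a compact set that does not depend on $\e$. The calculus is local, so the incompleteness of $\M$ plays no role. The following rules hold in operator norm, uniformly for $a,b$ in bounded subsets of $C_c^\infty$ \cite[Chapters 4, 5 and 14]{Zw}:
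\begin{gather}
\Op(a)\Op(b)=\Op(ab)+O(\e),\qquad\|\Op(a)\|\le\sup|a|+o(1),\label{eq:Q1}\\
\theta D^\alpha\Op(a)=\Op(\theta p^\alpha a)+O(\e),\qquad K_\e\Op(a)=\Op(\mathcal Ha)+O(\e),\label{eq:Q2}\\
\tfrac i\e[K_\e,\Op(a)]=\Op(p\cdot\nabla_xa-\nabla E\cdot\nabla_pa)+O(\e).\label{eq:Q3}
\end{gather}
Here $\theta$ is any smooth function with compact support in a chart. The remainders stay $O(\e)$ after applying $\theta D^\alpha$. In \eqref{eq:Q3} one uses that $a$ is scalar, so that it commutes with the subprincipal symbol of $K_\e$.

Finally, let $\nu$ be the measure on $T^*\M$ associated with a density matrix $\rho$. Then, with the same uniformity in $a$ and uniformly in $\rho$,
\begin{equation}\label{eq:Hus}
\int a\,d\nu=\tr\bigl(J\Op(a)J^*\rho\bigr)+O(\sqrt\e).
\end{equation}
It is enough to check this for $a$ supported over one chart. Let $\theta$ be a cutoff in this chart, equal to one near the projection of $\supp a$, and let $b=\theta u^*$. By \eqref{eq:Bcomm},
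\[
\int a\,d\nu=\sum_j\mu_j\int a\,|b\mathcal B\psi_j|^2=\sum_j\mu_j\langle b\psi_j,\mathcal B^*a\mathcal B\,b\psi_j\rangle+O(\sqrt\e).
\]
Now $b\psi_j=\theta J^*\psi_j$ in the chart, $\mathcal B^*a\mathcal B=\Op^w_\e(a)+O(\e)$, and $\theta\Op^w_\e(a)\theta=\Op(a)+O(\e)$. This proves \eqref{eq:Hus}.

\end{document}
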